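\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\HH}{\mathrm{H}}
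\newcommand{\RR}{\mathrm{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tp}{\mathrm{top}}

\begin{document}

\title{Counting points on varieties of any dimension in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm that computes the zeta function of any variety over $\F_q$, defined by equations of bounded degree in a bounded number of variables, in time polynomial in $\log q$. The exponent is linear in a sum of Betti numbers. In particular, the points modulo $p$ of any fixed scheme of finite type over $\Z$ can be counted in time polynomial in $\log p$, which answers a question of Serre. We also compute the mod-$\ell$ \'etale cohomology of a fixed quasi-projective variety over a number field, with its Galois action, in time polynomial in $\ell$. Saxena and Venkatesh had given randomised algorithms for a fixed smooth projective surface.
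\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $\cT$ be an affine scheme of finite type over $\Z$ and let $X\subset\A^n\times\cT$ be a closed subscheme, which we regard as a fixed family of varieties. A point $t\in\cT(\F_q)$ selects a member $X_t$, with zeta function
$$
Z(X_t/\F_q,T)=\exp\Big(\sum_{j\ge1}\#X_t(\F_{q^j})\frac{T^j}{j}\Big)\in\Q(T).
$$
Our running time is governed by the topology of the complex members and their coordinate slices. For $0\le k\le n$, let $B_k$ be the least positive integer such that
$$
\sum_i\dim\HH^i_c\big(\{x\in\CC^k : (x,a)\in X_t(\CC)\},\Q\big)\le B_k
\qquad\text{for all } a\in\CC^{n-k},\ t\in\cT(\CC).
$$
It exists by constructibility. Put $B=B_0+\dots+B_n$.

\begin{theorem}\label{thm:zeta}
There is an absolute constant $c$ with the following property. For every family $X$ as above, there is a deterministic algorithm that, given a finite field $\F_q$ and a point $t\in\cT(\F_q)$, computes $Z(X_t/\F_q,T)$ in $O((\log q)^{cB})$ bit operations.
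\end{theorem}

There is no hypothesis on the dimension, the singularities or the characteristic, and $X_t$ need not lift to characteristic zero. The two cases of most interest are these.

\begin{corollary}\label{cor:main}\hfill
\begin{itemize}
\item[(i)] For a fixed scheme $\mathcal X$ of finite type over $\Z$, the zeta function of $\mathcal X_{\F_p}$, and hence $\#\mathcal X(\F_p)$, can be computed deterministically, for every prime $p$, in time polynomial in $\log p$.
\item[(ii)] Fix $n,d\ge1$. The zeta function of a hypersurface of degree $\le d$ in $\A^n_{\F_q}$ can be computed deterministically in time $O((\log q)^{2c(d+1)^n})$. For a subvariety given by any linearly independent equations of degree $\le d$, the same holds with exponent $4c(24d+12)^n$.
\end{itemize}
\end{corollary}

The method also gives the cohomology groups themselves.

\begin{theorem}\label{thm:galois}
Let $\mathcal X$ be a fixed quasi-projective variety over a number field $K$. There is a deterministic algorithm that, given a prime $\ell$, computes the $\mathrm{Gal}(\overline K/K)$-modules $\HH^i(\mathcal X_{\overline K},\F_\ell)$ and $\HH^i_c(\mathcal X_{\overline K},\F_\ell)$ for all $i$, in time polynomial in $\ell$.
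\end{theorem}

\begin{remark}
These statements are proved in Section~\ref{sec:main}. Each algorithm contains a finite amount of data depending only on the fixed family or variety, such as stratifications and monodromy matrices. We do not estimate the cost of finding these data, or the constants implied by $O(\cdot)$.
\end{remark}

\subsection{Motivation}
The problem goes back to the preface of Serre's lectures \cite{serre}.

\begin{question}[Serre]
For a scheme $\mathcal X$ of finite type over $\Z$, can $\#\mathcal X(\F_p)$ be computed in time polynomial in $\log p$?
\end{question}

Corollary~\ref{cor:main}(i) gives a positive answer. Part (ii) is stronger, because the coefficients of the equations belong to the input. It is the analogue in all dimensions of the theorems of Schoof and Pila.

\subsection{Prior work \& special cases}
Schoof \cite{schoof} treated elliptic curves, and Pila \cite{pila} treated curves and abelian varieties. For hyperelliptic curves of genus $g$ in large characteristic, Abelard, Gaudry and Spaenlehauer \cite{ags} obtained expected time $O((\log q)^{cg})$. Theorem~\ref{thm:zeta} gives a deterministic bound of this shape, since $B=O(g)$ for the family $y^2=f(x)$. Couveignes, Edixhoven and their collaborators \cite{ce} computed the Galois representations of modular forms of level one in polynomial time, and proposed the case of surfaces.

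The closest work is that of Saxena and Venkatesh \cite{sv}. They give randomised algorithms for the mod-$\ell$ cohomology of a fixed smooth projective surface over a number field, and for its zeta function at large primes of good reduction. The factor of the zeta function coming from $\HH^1$ is treated in \cite{rsv}. In arbitrary dimension, \'etale cohomology was known to be computable \cite{mo,ptv}, without a polynomial bound. The $p$-adic algorithm of Lauder and Wan \cite{lw} is polynomial for fixed $p$. Harvey \cite{harvey} handles a fixed scheme over $\Z$ in time $p^{1/2+o(1)}$ for one prime, and in polynomial time on average over all primes up to a bound.

\subsection{Obstructions in the prior techniques}
The algorithm of \cite{sv} fibres a surface into curves and starts from equations for the $\ell$-torsion of the Jacobian of the generic fibre. When the fibres have dimension two or more, their cohomology is in general not carried by an abelian variety, and there are no such equations to start from.

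A second difficulty appears when the variety is part of the input. The branch points of the relevant covers of $\PP^1$ then have logarithmic height about $\log q$. The Arakelov bounds of Javanpeykar \cite{javan}, used in \cite{sv}, are exponential in this quantity.

\subsection{Proof ideas}
Topology gives the groups $\HH^i(\mathcal X(\CC),\F_\ell)$, and all monodromy actions on them, by reducing fixed matrices modulo $\ell$. Only the Galois action is missing. We recover it by attaching an algebraic number to each cohomology class, in a Galois-equivariant way. A class in $\HH^1$ of a sheaf on the line is a torsor, hence a cover of $\PP^1$ of degree polynomial in $\ell$ with known monodromy. The Galois action on such classes is determined by its action on covers and on one stalk of the sheaf. That stalk is the cohomology of a variety of smaller dimension, so we can argue by induction.

Everything thus rests on a polynomial-time form of Riemann's existence theorem. We represent a pointed cover by the space of truncated Taylor expansions of its holomorphic differentials. We show that this space has height polynomial in the degree and linear in the height of the branch points. We then approximate it by solving a linear least-squares problem, and recover it exactly. The same subroutine carries the Galois action from one fixed member of a family to a lift of the input.

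Several of the ideas have earlier sources. The combination of height bounds with approximation is the strategy of \cite{ce}. Mascot \cite{mascot} observes that the d\'evissage to curves can in principle be iterated. Torsors are used to compute $\HH^1$ by Jin \cite{jin} and Levrat \cite{levrat}. Our height bound is an instance of Bost's slope method \cite{bost}, and its $p$-adic part is close to estimates of Dwork and Robba \cite{dr} and to Lenstra's bound on the different in \cite{javan}. Klug, Musty, Schiavone and Voight \cite{kmsv}, following Hejhal, compute covers by linear algebra on power series, without an analysis of the running time. The geometry in Section~\ref{subsec:full} is due to Beilinson and Nori \cite{nori}.

\subsection{Leitfaden}
Section~\ref{sec:prelim} explains how Galois sets, sheaves and covers are represented. Section~\ref{sec:sub} contains the height bound and the algorithm for covers. Section~\ref{sec:dev} carries out the induction on dimension. Section~\ref{sec:main} proves the main results, apart from the running time of the point-counting algorithm, which is bounded in Section~\ref{sec:comp}. Appendix~\ref{app:rec} extracts the characteristic polynomial of Frobenius.

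\section{Cohomological preliminaries}\label{sec:prelim}

Throughout, $\Qb$ is the algebraic closure of $\Q$ in $\CC$, number fields are subfields of $\Qb$, and $\Gamma_K=\mathrm{Gal}(\Qb/K)$. Height means absolute logarithmic Weil height. Algorithms are deterministic and time is counted in bit operations. The symbol $\poly(\cdot)$ denotes a polynomial whose degree and coefficients are absolute constants. Varieties may be reducible.

\subsection{Galois sets}
An algebraic number is stored as its minimal polynomial with an isolating approximation. A finite field is given by an irreducible polynomial over its prime field. We use three standard facts.
\begin{itemize}
\item[(F1)] Distinct algebraic numbers of degree $\le k$ and height $\le h$ differ by at least $\exp(-\poly(k,h))$. Such a number can be recovered in time $\poly(k,h)$ from an approximation to $\poly(k,h)$ bits \cite{kll}.
\item[(F2)] Polynomials over a given number field can be factored in polynomial time \cite{landau}. In particular, an algebraic number known to lie in the field can be expressed in a given primitive element.
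\item[(F3)] Given an order in a number field and a prime $p$, an overorder that is maximal at $p$ can be computed in polynomial time \cite{bl}.
\end{itemize}

\begin{definition}
A \emph{labelling} of a finite $\Gamma_K$-set $\Xi$ is an injective $\Gamma_K$-equivariant map $\lambda:\Xi\to\Qb$. Its \emph{height} is the largest height of a value.
\end{definition}

Our algorithms receive $\Xi$ as a list, without its Galois action. A labelling determines the action.

\begin{lemma}\label{lem:code}
Suppose that for each $\xi\in\Xi$ we are given a multiset $\Sigma(\xi)$ of at most $a$ vectors in $\Qb^a$, with coordinates of height $\le h$. Suppose that $\xi\mapsto\Sigma(\xi)$ is injective and $\Gamma_K$-equivariant. Then a labelling of $\Xi$ of height at most $\poly(a,\#\Xi)(1+h)$ can be computed in time polynomial in $[K:\Q]$, $a$ and the length of the input.
\end{lemma}

\begin{proof}
Put
$$
P_\xi(T_0,T_1)=\prod_{v\in\Sigma(\xi)}\Big(T_0+\sum_{j=1}^a v_jT_1^j\Big).
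$$
These polynomials have degree $\le a^2$, and they are distinct by unique factorisation. So they take distinct values at some integer point with coordinates in $[0,(a\,\#\Xi)^2]$. At every such integer point the values are equivariant in $\xi$. They therefore have degree at most $[K:\Q]\,\#\Xi$, and the formula gives the stated height bound. Evaluate numerically, apply (F1), and search for a point with distinct values.
\end{proof}

A labelling restricts to any stable subset. Lemma~\ref{lem:code} also gives labellings of disjoint unions and of quotients: for a quotient, let $\Sigma$ be the set of labels in a fibre.

\subsection{Systems of sheaves}
A \emph{system} $\cF$ on a $K$-variety $\cT$ consists of
\begin{itemize}
\item a sheaf $\cF^\tp$ of finitely generated $\Z[1/N]$-modules on $\cT(\CC)$, for some $N$, constructible for a partition of $\cT$ into locally closed $K$-subvarieties;
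\item for each prime $\ell\nmid N$, a constructible \'etale $\F_\ell$-sheaf $\cF_\ell$ on $\cT$, with an isomorphism between its analytification and $\cF^\tp/\ell$.
\end{itemize}
Morphisms are compatible collections of maps, and we always allow $N$ to be replaced by a multiple. The \emph{rank} of $\cF$ is the largest rank of a stalk of $\cF^\tp$. We write $\mathbf 1$ for the constant system $(\Z,(\F_\ell)_\ell)$.

A constructible sheaf has finitely many isomorphism classes of stalks, so all stalks become free after $N$ is enlarged. Applying this to kernels and cokernels shows that systems form an abelian category, and that a given exact sequence stays exact modulo every large $\ell$. Pullbacks, $\RR^if_*$ and $\RR^if_!$ of systems are again systems. This follows from constructibility, Artin's comparison theorem \cite[Exp.~XVI]{sga4} and the long exact sequence for multiplication by $\ell$. The twist $\cF(-1)$ has \'etale components $\mathcal Hom(\mu_\ell,\cF_\ell)$ and the same topological sheaf as $\cF$, using $e^{2\pi i/\ell}$.

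Each of our algorithms involves finitely many systems and morphisms. Their stalks at given points, their monodromy, and the maps between them are therefore described, for all large $\ell$, by reducing finitely many fixed matrices over $\Z[1/N]$.

\subsection{Covers of the line}\label{subsec:covers}
Let $S\subset\Qb$ be finite. An \emph{$S$-cover} is a finite map $x:Y\to\PP^1$ from a smooth projective curve over $\Qb$, possibly disconnected, which is unramified outside $S\cup\{\infty\}$. Choose disjoint parallel rays from the points of $S$ to $\infty$. The direction $1+ji$ works for some integer $0\le j\le(\#S)^2$. The complement of the rays in $\CC$ is simply connected. A \emph{presentation} of the cover consists of its set of sheets over this complement and, for each $s\in S$, the permutation obtained by crossing the ray at $s$.

By Riemann's existence theorem, the presentation determines the cover. The points of $Y$ above $s$ correspond to the cycles of the permutation at $s$, and the unramified ones to its fixed points. A presentation lets us lift polygonal paths with algebraic vertices in polynomial time, by listing the crossings. Conversely, if we can lift such paths, we obtain a presentation by lifting one loop around each point of $S$.

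\section{Essential subroutines}\label{sec:sub}

In this section we pass from presentations of covers to algebraic data. The set $S$ has $r$ elements, each of height $\le h$.

\subsection{The jet subspace}
A \emph{pointed cover} is a tuple $\mathbf Y=(Y,x,y_0,y_1)$, where $x:Y\to\PP^1$ is a connected $S$-cover of degree $\le D$ and genus $g\ge2$, and $y_0,y_1\in x^{-1}(S)$ are points at which $x$ is unramified. We allow $y_0=y_1$. By Riemann--Hurwitz, $2g-2<rD$. Put $L=rD^2$ and $V=\HH^0(Y,\Omega^1)$. At $y_i$, expand $\omega\in V$ as
$$
\omega=\sum_{j\ge1}a_{i,j}\,t^j\,\frac{dt}{t},\qquad t=x-x(y_i).
$$
Define $J:V\to\Qb^{2L}$ by $J\omega=(a_{i,j})_{i\in\{0,1\},\,1\le j\le L}$. It is injective because $L>2g-2$.

\begin{definition}
The \emph{jet subspace} of $\mathbf Y$ is $W(\mathbf Y)=J(V)\subset\Qb^{2L}$.
\end{definition}

The construction is algebraic, so $W(\sigma\mathbf Y)=\sigma W(\mathbf Y)$ for all $\sigma\in\Gamma_\Q$.

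\begin{lemma}\label{lem:complete}
Two pointed covers $\mathbf Y,\mathbf Y'$ with $x(y_i)=x'(y_i')$ for $i=0,1$ and with $W(\mathbf Y)=W(\mathbf Y')$ are isomorphic.
\end{lemma}

\begin{proof}
Let $\omega\mapsto\omega'$ be the isomorphism $V\to V'$ with $J\omega=J'\omega'$. Consider the component of the normalisation of $Y\times_{\PP^1}Y'$ through $(y_i,y_i')$. It is an $S$-cover of degree $\le D^2$, so its canonical divisor has degree less than $L$. The pullbacks of $\omega$ and $\omega'$ differ by a form vanishing to order at least $L$ at that point, so they are equal. Hence $\omega$ and $\omega'$ have the same full expansions at $y_i$ and $y_i'$.

The function field of $Y$ is generated by $x$ and the functions $\omega/dx$. Indeed, they generate the function field of a quotient $Y''$ of $Y$ to which every $\omega\in V$ descends. The descended forms are holomorphic, so $Y''$ has genus at least $g\ge2$, and $Y''=Y$ by Riemann--Hurwitz.

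Expansion at $y_0$ and $y_0'$ therefore identifies both function fields with the same subfield of $\Qb((t))$. This gives an isomorphism $Y\to Y'$ over $\PP^1$ that matches $y_0$ with $y_0'$ and $\omega$ with $\omega'$. The expansions at $y_1$ and $y_1'$ agree on generators, so it also matches $y_1$ with $y_1'$.
\end{proof}

\subsection{Height of the jet subspace}
Let $K'$ be a Galois extension of $\Q$ over which $\mathbf Y$ and the points of $S$ are defined, and over which $Y$ has semistable reduction. In this subsection $V$ is taken over $K'$. For a place $v$ of $K'$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and put $d_v=[K'_v:\Q_v]/[K':\Q]$.

For finite $v$, give $V\otimes K'_v$ the norm whose unit ball consists of the sections of the dualising sheaf of a semistable model. This norm is independent of the model and compatible with field extensions. For infinite $v$, use $\|\omega\|_v^2=\frac i2\int\omega\wedge\overline\omega$. On coordinate spaces use the maximum norm at finite places and the Hermitian norm at infinite places. For a generator $\mathbf e$ of $\wedge^gV$, the stable Faltings height of $Y$ and the height of $W=W(\mathbf Y)$ are
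$$
h_F(Y)=-\sum_v d_v\log\|\mathbf e\|_v,\qquad
h(W)=\sum_v d_v\log\|(\wedge^gJ)\mathbf e\|_v\ge0 .
$$
The only input from Arakelov theory is Bost's inequality
\begin{equation}\label{eq:bost}
h_F(Y)\ge-g\log(2\pi);
\end{equation}
see \cite[Corollaire 8.4]{gr}, or \cite[Lemma 2.4.4]{javan} for this normalisation.

Let $\varrho_v$ be the minimum of $|s-s'|_v$ over distinct $s,s'\in S$.

\begin{lemma}\label{lem:padic}
For each $j\ge1$ there is a positive integer $n_j$, depending only on $j$ and $D$, with $\log n_j\le\poly(j,D)$, such that for every finite place $v$ and every $\omega$ with $\|\omega\|_v\le1$,
$$
|a_{i,j}|_v\le|n_j|_v^{-1}\varrho_v^{-j}.
$$
\end{lemma}

\begin{proof}
We drop the index $v$. Choose a difference $\gamma$ of two points of $S$ with $|\gamma|=\varrho$, and put
$$
\tau=\frac{x-x(y_i)}{\gamma},\qquad \theta=\tau\frac{d}{d\tau},\qquad f=\frac{\omega}{d\tau/\tau},\qquad C=|D!|^{-1}.
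$$
The cover is unramified over $0<|\tau|<1$. After a finite extension of $K'_v$, every projective model of $Y$ is dominated by a semistable one \cite{liu}. So we may choose a semistable model, over a complete discrete valuation ring $\cO$, on which $\tau$ extends to a morphism to $\PP^1_\cO$.

\emph{Step 1: bounds above the Gauss norm.} Let $|\cdot|_\eta$ be an absolute value of the function field of $Y$ extending the Gauss norm in $\tau$. It belongs to a component of the special fibre which maps onto the special fibre of $\PP^1_\cO$, with degree $\le D$. Choose a closed point of this component at which the special fibre is smooth and $\tau$ is finite. Its completed local ring is $\cO'[[w]]$, with $\cO'/\cO$ unramified, and the Gauss norm in $w$ induces $|\cdot|_\eta$.

Write $\tau=\sum b_mw^m$. The reduction of $\tau$ has local degree $\le D$, so $b_m$ is a unit for some $1\le m\le D$. Hence $|d\tau/dw|_\eta\ge|m|\ge C^{-1}$. The derivation $d/dw$ does not increase the Gauss norm, and $\omega\in\cO'[[w]]\,dw$. It follows that
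\begin{equation}\label{eq:gauss}
|f|_\eta\le C,\qquad |\theta\phi|_\eta\le C|\phi|_\eta\quad\text{for every rational function $\phi$ on $Y$}.
\end{equation}

\emph{Step 2: isolating one coefficient.} Let $\mathcal N$ be the set of rationals in $[0,j)$ with denominator $\le D$, so that $\#\mathcal N\le jD^2$. Put
$$
f_j=\tau^{-j}\prod_{\nu\in\mathcal N}(\theta-\nu)\,f .
$$
At any point above $\tau=0$, the function $f$ is a power series in $\tau^{1/e}$ for some $e\le D$, and the operator kills all its terms of exponent less than $j$. So $f_j$ has no pole above $\tau=0$. It has none above $0<|\tau|<1$ either, since the cover is unramified there. Moreover
$$
f_j(y_i)=a_{i,j}\,\gamma^j\prod_{\nu\in\mathcal N}(j-\nu).
$$
As $|\nu|\le C$ for $\nu\in\mathcal N$, the bounds \eqref{eq:gauss} give $|f_j|_\eta\le C':=C^{\#\mathcal N+1}$ for every $\eta$.

\emph{Step 3: the maximum principle.} The $m$-th coefficient $c_m(\tau)$ of the characteristic polynomial of $f_j$ over the field of rational functions in $\tau$ has Gauss norm $\le (C')^m$, and has no pole in $|\tau|<1$. Its denominator can thus be written as a product of factors $1-\tau/\beta$ with $|\beta|\ge1$. Each such factor has Gauss norm $1$ and value $1$ at $0$, so $|c_m(0)|\le (C')^m$. Since $f_j(y_i)$ is a root of the polynomial specialised at $\tau=0$, we get $|f_j(y_i)|\le C'$. The lemma follows with $n_j=(D!)^{\#\mathcal N+1}\prod_{\nu\in\mathcal N}(j-\nu)$.
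\end{proof}

\begin{theorem}[Height bound]\label{thm:height}
We have $h(W)\le\poly(r,D)(1+h)$. If the isomorphism class of $\mathbf Y$ has at most $k$ conjugates under $\Gamma_\Q$, then every holomorphic form $\omega$ on $Y(\CC)$ satisfies
$$
\|\omega\|\le\exp\big(k\,\poly(r,D)(1+h)\big)\,\|J\omega\|.
$$
\end{theorem}

\begin{proof}
Let $v$ be infinite. The disc $|t|_v<\varrho_v$ contains no branch point except possibly its centre, and $x$ is unramified at $y_i$. So the disc lifts isomorphically to a neighbourhood of $y_i$. Integrating over it gives $\|\omega\|_v^2\ge\pi\sum_j|a_{i,j}|_v^2\varrho_v^{2j}/j$. Thus the operator norm of $J$ satisfies $\|J\|_v\le\sqrt{L}\max(1,\varrho_v^{-1})^L$. For finite $v$, Lemma~\ref{lem:padic} gives $\|J\|_v\le|n_1\cdots n_L|_v^{-1}\max(1,\varrho_v^{-1})^L$.

The sum $\sum_vd_v\log^+\varrho_v^{-1}$ is at most the sum of the heights of the differences $s-s'$, which is at most $r^2(2h+\log2)$. Therefore
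$$
H_0:=\sum_vd_v\log^+\|J\|_v\le\poly(r,D)(1+h).
$$
By the definitions of the two heights,
\begin{equation}\label{eq:slope}
h(W)+h_F(Y)=\sum_vd_v\log\|\wedge^gJ\|_v\le gH_0.
\end{equation}
With \eqref{eq:bost}, this proves the first assertion.

Let $\sigma_1\ge\dots\ge\sigma_g>0$ be the singular values of $J$ for the given embedding $K'\subset\CC$. The infinite places at which $\mathbf Y$ is isomorphic to the given complex cover have total weight at least $1/k$, and they have the same singular values. Hence $\log\sigma_1\le kH_0$. The sum in \eqref{eq:slope} is at least $-g\log(2\pi)$, and the other places contribute at most $gH_0$ to it. So $\log(\sigma_1\cdots\sigma_g)\ge-kg(H_0+\log2\pi)$, and $\log\sigma_g\ge-kg(2H_0+\log2\pi)$.
\end{proof}

\subsection{Computing the jet subspace}
Suppose that $\mathbf Y$ is given by a presentation. Let $k$ bound both the number of its conjugates and the degrees of the points of $S$. In this subsection, $V$ and $W$ are complex vector spaces, and norms of forms are $L^2$-norms. The letter $E$ denotes a quantity of the form $\exp(\poly(r,D,k,h))$. It may change from line to line, but it never depends on the truncation order $N$ introduced below.

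We first cover $\PP^1(\CC)$ by discs. Each disc $\Delta$ has a coordinate $\zeta$, and we write $\rho\Delta=\{|\zeta|<\rho\}$, with $\Delta=1\Delta$. By (F1) there is a power of two $\delta\in[1/E,1]$ such that the points of $S$ have modulus $\le1/\delta$ and mutual distances $\ge\delta$. The \emph{special} discs have coordinates $\zeta=8(x-s)/\delta$ for $s\in S$, and $\zeta=8/(\delta x)$. They are disjoint. An \emph{ordinary} disc has coordinate $\zeta=(x-x_0)/\varrho$, where $\mathrm{dist}(x_0,S)\ge8\varrho$. In all cases $8\Delta$ contains no branch point except possibly its centre.

\begin{lemma}\label{lem:discs}
In polynomial time one can find $O(r\log(2/\delta))$ ordinary discs, with centres of modulus $\le E$ and radii in $[1/E,E]$, such that these and the special discs have the following properties.
\begin{itemize}
\item[(a)] The discs $\frac12\Delta$ cover $\PP^1(\CC)$.
\item[(b)] Two distinct discs that meet can be ordered as $\Delta,\Delta'$, with $\Delta'$ ordinary and $2\Delta'\subset4\Delta$.
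\end{itemize}
\end{lemma}

\begin{proof}
Start with the closed square of side $32/\delta$ centred at $0$, and treat a square of side $a$ and centre $x_0$ as follows. Discard it if it lies in $\frac12\Delta$ for a special disc $\Delta$. Otherwise, if $\mathrm{dist}(x_0,S)\ge16a$, output the disc of centre $x_0$ and radius $2a$. Otherwise, cut it into four squares. Only $O(r)$ squares of each size are cut, and none with $17a<\delta/16$. This gives the count and (a).

For (b), if both discs are ordinary, let $\Delta'$ be one of smaller or equal radius. Suppose an ordinary disc $\Delta'$, of centre $x_0$ and radius $\varrho$, meets the special disc at $s$. Then $8\varrho\le\delta/8+\varrho$, so $\Delta'$ is the smaller disc and the inclusion holds. If it meets the special disc at $\infty$, then $|x_0|+\varrho>8/\delta$ and $8\varrho\le|x_0|+1/\delta$. These inequalities give $|x_0|-2\varrho>5/\delta$, which suffices.
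\end{proof}

Index by $\alpha$ the connected components of the sets $x^{-1}(8\Delta)$. Each is a disc with a coordinate $w_\alpha$ such that $w_\alpha^{e}=\zeta$, for some $e\le D$. Let $U_\alpha(\rho)$ be its part above $\rho\Delta$, and put $U_\alpha=U_\alpha(1)$. Call $(\alpha,\beta)$ \emph{adjacent} if they lie above discs $\Delta,\Delta'$ as in (b) and $U_\beta(2)\subset U_\alpha(4)$. If $\alpha\ne\beta$ and $U_\alpha$ meets $U_\beta$, then the pair is adjacent in some order, by connectedness.

Let $N\ge L$ and $\varepsilon=2^{-N/D}$. The \emph{truncation} $[\psi]$ of a holomorphic form $\psi$ on $U_\alpha(\rho)$ keeps the terms $w_\alpha^j\,dw_\alpha$ with $j<N$. The monomials are orthogonal on every $U_\alpha(\rho)$, so
\begin{equation}\label{eq:trunc}
\|[\psi]\|_{U_\alpha(\rho)}\le\|\psi\|_{U_\alpha(\rho)},\qquad
\|\psi-[\psi]\|_{U_\alpha(\rho/2)}\le\varepsilon\|\psi\|_{U_\alpha(\rho)}.
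\end{equation}
Let $\mathcal H$ be the finite-dimensional Hilbert space of tuples $\varphi=(\varphi_\alpha)$ of truncated forms, with $\|\varphi\|^2=\sum\|\varphi_\alpha\|^2_{U_\alpha(4)}$. Define the \emph{mismatch operator} by
$$
\mathsf M\varphi=\big([(\varphi_\alpha-\varphi_\beta)|_{U_\beta(2)}]\big)_{(\alpha,\beta)\text{ adjacent}},
$$
where each entry is truncated in $w_\beta$ and measured on $U_\beta(2)$. The points $y_0,y_1$ are centres of discs $U_\alpha$. Taking expansions there defines $\mathsf J:\mathcal H\to\CC^{2L}$, with $\|\mathsf J\|\le E$.

\begin{lemma}[Stability]\label{lem:stable}\hfill
\begin{itemize}
\item[(i)] For each $\omega\in V$ there is $\varphi\in\mathcal H$ with $\mathsf J\varphi=J\omega$, $\|\varphi\|\le E\|\omega\|$ and $\|\mathsf M\varphi\|\le E\varepsilon\|\omega\|$.
\item[(ii)] For each $\varphi\in\mathcal H$ we have $\mathrm{dist}(\mathsf J\varphi,W)\le E(\|\mathsf M\varphi\|+\varepsilon\|\varphi\|)$.
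\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $\varphi_\alpha$ be the truncation of $\omega$ and apply \eqref{eq:trunc} with $\rho=8$.

For (ii), put $m=\|\mathsf M\varphi\|+2\varepsilon\|\varphi\|$. By \eqref{eq:trunc} with $\rho=2$, we have $\|\varphi_\alpha-\varphi_\beta\|_{U_\alpha\cap U_\beta}\le m$ for all $\alpha,\beta$. By Lemma~\ref{lem:discs}(a), there is a partition of unity on $\PP^1(\CC)$, subordinate to the discs $\Delta$, whose gradients are at most $E$ in the spherical metric. Lift it to a partition of unity $(\chi_\alpha)$ subordinate to $(U_\alpha)$, and set $\psi=\sum\chi_\alpha\varphi_\alpha$. Then
$$
\|\psi-\varphi_\alpha\|_{U_\alpha}\le Em,\qquad
d\psi=\sum_{\alpha,\beta}\chi_\alpha\,d\chi_\beta\wedge(\varphi_\beta-\varphi_\alpha).
$$
The Hodge decomposition of the $(1,0)$-form $\psi$ is an orthogonal sum $\psi=\omega+\partial f$, with $\omega\in V$ and $f$ smooth. Let $\mu$ be the pullback to $Y$ of the spherical area form. By Stokes' theorem and Cauchy--Schwarz,
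\begin{equation}\label{eq:stokes}
\|\partial f\|^2=\frac i2\int_Y\psi\wedge d\overline f=\frac i2\int_Y\overline f\,d\psi\le Em\,\|f\|_{L^2(\mu)}.
\end{equation}

We claim that $\|f\|_{L^2(\mu)}\le E\|\partial f\|$ after a constant is added to $f$. On a compact Riemann surface $\|df\|^2=2\|\partial f\|^2$. On $U_\alpha$, the measure $\mu$ is at most $E$ times Lebesgue measure in $w_\alpha$. The Poincar\'e inequality for the unit disc therefore gives constants $f_\alpha$ with $\|f-f_\alpha\|_{L^2(U_\alpha,\mu)}\le E\|\partial f\|$. If $U_\alpha(\frac12)$ meets $U_\beta(\frac12)$, then the image of $U_\alpha\cap U_\beta$ contains a spherical disc of radius $1/E$. So $\mu(U_\alpha\cap U_\beta)\ge1/E$, and $|f_\alpha-f_\beta|\le E\|\partial f\|$. The polynomially many sets $U_\alpha(\frac12)$ cover the connected surface $Y$, and the claim follows.

Now \eqref{eq:stokes} gives $\|\partial f\|\le Em$. Hence $\|\varphi_\alpha-\omega\|_{U_\alpha}\le Em$ for all $\alpha$, and $\|\mathsf J\varphi-J\omega\|\le Em$.
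\end{proof}

Let $\mathsf P$ be the orthogonal projector of $\CC^{2L}$ onto $W$. Put
\begin{equation}\label{eq:proj}
\mathsf A=(1+\varepsilon^{-2}\mathsf M^*\mathsf M)^{-1},\qquad
\mathsf G=\mathsf J\mathsf A\mathsf J^*,\qquad
\mathsf P_N=1-\sqrt\varepsilon\,(\mathsf G+\sqrt\varepsilon)^{-1}.
\end{equation}

\begin{lemma}[Approximation]\label{lem:approx}
We have $\|\mathsf P_N-\mathsf P\|\le E\sqrt\varepsilon$.
\end{lemma}

\begin{proof}
For a unit vector $v\in\CC^{2L}$, the tuple $\varphi=\mathsf A\mathsf J^*v$ satisfies
$$
\|\varphi\|^2+\varepsilon^{-2}\|\mathsf M\varphi\|^2=\langle\mathsf A^{-1}\varphi,\varphi\rangle=\langle\mathsf J^*v,\mathsf A\mathsf J^*v\rangle\le E.
$$
By Lemma~\ref{lem:stable}(ii), $\mathsf Gv=\mathsf J\varphi$ is within $E\varepsilon$ of $W$. As $\mathsf G$ is Hermitian, the matrix $\mathsf G_0=\mathsf P\mathsf G\mathsf P$ satisfies $\|\mathsf G-\mathsf G_0\|\le E\varepsilon$.

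Next let $v=J\omega$ be a unit vector in $W$. Theorem~\ref{thm:height} gives $\|\omega\|\le E$. So Lemma~\ref{lem:stable}(i) gives $\varphi$ with $\mathsf J\varphi=v$ and $\langle\mathsf A^{-1}\varphi,\varphi\rangle\le E$. By Cauchy--Schwarz,
$$
1=|\langle\varphi,\mathsf J^*v\rangle|^2\le\langle\mathsf A^{-1}\varphi,\varphi\rangle\,\langle\mathsf Gv,v\rangle\le E\langle\mathsf Gv,v\rangle.
$$
Thus $\mathsf G_0$ is at least $1/E$ on $W$, and it vanishes on $W^\perp$. Consequently $1-\sqrt\varepsilon(\mathsf G_0+\sqrt\varepsilon)^{-1}$ is within $E\sqrt\varepsilon$ of $\mathsf P$. Both $\mathsf G$ and $\mathsf G_0$ are positive semidefinite. By the resolvent identity, replacing $\mathsf G_0$ by $\mathsf G$ changes this matrix by at most $\varepsilon^{-1/2}\|\mathsf G-\mathsf G_0\|\le E\sqrt\varepsilon$.
\end{proof}

\begin{algorithm}
\caption{\texttt{Computing the jet subspace}}\label{algo:jet}
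\begin{itemize}
\item \textbf{Input:} A presentation of a pointed cover $\mathbf Y$, and the bound $k$.
\item \textbf{Output:} The reduced echelon basis of $W(\mathbf Y)$.
\end{itemize}
\begin{algorithmic}[1]
\STATE Construct the discs of Lemma~\ref{lem:discs}, their lifts and the adjacent pairs.
\STATE For a sufficiently large $N=\poly(r,D,k,h)$, approximate $\mathsf P$ using \eqref{eq:proj}.
\STATE Start with $I=\emptyset$. For $j=1,\dots,2L$, add $j$ to $I$ if the principal minor of $\mathsf P$ on $I\cup\{j\}$ is nonzero.
\STATE Approximate the columns of $\mathsf P_{\bullet,I}(\mathsf P_{I,I})^{-1}$ and recover their entries by (F1).
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:jet}
Algorithm~\ref{algo:jet} is correct and runs in time $\poly(r,D,k,h)$.
\end{theorem}

\begin{proof}
Adjacency, and the branch of $w_\alpha$ on $U_\beta(2)$, are found by lifting segments. On $U_\beta(2)$, the coordinate $w_\alpha$ is an $e$-th root of a fractional linear function of $w_\beta$. So the binomial series gives the matrices of $\mathsf M$ and $\mathsf J$, in the orthonormal monomial bases, to $b$ bits in time $\poly(r,D,k,h,N,b)$. The two matrices inverted in \eqref{eq:proj} are bounded below by $1$ and by $\sqrt\varepsilon$, and above by $E\varepsilon^{-2}$. Inversion therefore loses only polynomially many bits. By Lemma~\ref{lem:approx}, we obtain $b$ bits of $\mathsf P$ in time $\poly(r,D,k,h,b)$.

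The space $W$ is defined over a number field of degree $\le k$. Let $(p_{I'})$ be its vector $p$ of Pl\"ucker coordinates. If $p_{I'}\ne0$, scale so that $p_{I'}=1$. Then all local terms of $h(W)$ are nonnegative, so $\log\|p\|\le k\,h(W)$ and
$$
\det\mathsf P_{I',I'}=|p_{I'}|^2/\|p\|^2\ge e^{-2k\,h(W)}.
$$
A principal minor $\det\mathsf P_{I,I}$ is the Gram determinant of the coordinate functionals indexed by $I$, restricted to $W$. These have norm $\le1$. If the minor is nonzero, then $I$ extends to a set $I'$ as above, and $\det\mathsf P_{I,I}\ge\det\mathsf P_{I',I'}$. By Theorem~\ref{thm:height}, polynomial precision therefore decides every test in Step~3, and that step finds the pivots of $W$.

The columns in Step~4 form the basis of $W$ which is the identity on the pivots. Their entries are, up to sign, ratios of Pl\"ucker coordinates. They have degree $\le k$ and height $\le h(W)$, so (F1) applies.
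\end{proof}

\subsection{Labelling a set of covers}
Now suppose that $S$ is stable under $\Gamma_K$, and fix $u\in S\cap K$.

\begin{definition}
A \emph{decorated cover} is an $S$-cover $x:Y\to\PP^1$, unramified above $u$, with an injective map $\lambda:x^{-1}(u)\to\Qb$ and a set $A\subset x^{-1}(S\setminus\{u\})$ of points at which $x$ is unramified. We call the values of $\lambda$ the \emph{tags}, and the points of $A$ the \emph{marks}.
\end{definition}

Isomorphisms must preserve tags and marks. An element $\sigma\in\Gamma_K$ sends $(Y,\lambda,A)$ to $(\sigma Y,\sigma\lambda\sigma^{-1},\sigma A)$. The rest of the paper uses this section only through the next theorem.

\begin{theorem}\label{thm:label}
Let $\Xi$ be a finite $\Gamma_K$-set with an injective equivariant map to the set of isomorphism classes of decorated covers of degree $\le D$. Suppose that we are given a presentation of each of these covers, with its tags and marks, and that the tags and the points of $S$ have height $\le h$. Then a labelling of $\Xi$ of height at most
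$$
\poly(r,D,\#\Xi)(1+h)
$$
can be computed in time $\poly(r,D,\#\Xi,h,[K:\Q])$.
\end{theorem}

\begin{proof}
We first make all genera at least two. Choose distinct integers $c_1,\dots,c_6\in[1,r+6]$ outside $S$, and add them to $S$. Replace each $Y$ by its normalised fibre product with the genus two curve $w^2=\prod(x-c_j)$. Replace the marks by their preimages and the tags by the pairs $(\lambda,w)$. This is equivariant. An isomorphism of the new decorated covers commutes with $w\mapsto-w$ above $u$, hence everywhere, so it descends to the old ones. Injectivity is thus preserved.

For $\xi\in\Xi$, consider all pairs $y_0\in x^{-1}(u)$, $y_1\in x^{-1}(u)\cup A$ lying on a common component $Y_0$ of its cover. To such a pair attach a vector listing the tag of $y_0$, the number $x(y_1)$, the tag of $y_1$ if $x(y_1)=u$, and the reduced echelon basis of $W(Y_0,x,y_0,y_1)$. Pad each part with zeros to a fixed length. Let $\Sigma(\xi)$ be the multiset of these vectors. It is equivariant in $\xi$. Each of these pointed covers has at most $[K:\Q]\,\#\Xi\,\poly(r,D)$ conjugates. So Theorem~\ref{thm:jet} computes $\Sigma(\xi)$, and Theorem~\ref{thm:height} bounds its heights.

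Suppose $\Sigma(\xi)=\Sigma(\xi')$. Fix a component $Y_0$ for $\xi$ and a point $y_0$ on it above $u$. Applying Lemma~\ref{lem:complete} to the pair $(y_0,y_0)$ gives an isomorphism $\iota$ from $Y_0$ to a component for $\xi'$, sending $y_0$ to the point with the same tag. An isomorphism of connected covers is determined by the image of one unramified point. So the isomorphism obtained from any other pair $(y_0,y_1)$ is again $\iota$. Hence $\iota$ preserves tags and sends marks to marks, and by symmetry so does $\iota^{-1}$. Tags are distinct, so these maps combine to an isomorphism of decorated covers, and $\xi=\xi'$. Lemma~\ref{lem:code} now gives the labelling.
\end{proof}

\section{The d\'evissage}\label{sec:dev}

Let $\cF$ be a system on a $K$-variety $\cT$. For a closed point $z$ of $\cT$, the disjoint union $\cF_\ell[z]$ of the stalks $\cF_{\ell,t}$, over $t\in z(\Qb)$, is a finite $\Gamma_K$-set. We list its elements using fixed bases of the stalks of $\cF^\tp$.

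\begin{definition}
The system $\cF$ has \emph{cost} $\beta\ge1$ if, for every closed point $z$, there is an algorithm that on input a large prime $\ell$ computes a labelling of $\cF_\ell[z]$ of height $O(\ell^\beta)$ in time $O(\ell^{\kappa\beta})$. The algorithm and the implied constants may depend on $\cF$ and $z$. We call $\cF$ \emph{$\beta$-filtered} if it has a finite filtration by subsystems whose graded pieces have cost $\beta$.
\end{definition}

The absolute constant $\kappa$ is chosen as follows. Each construction in Lemmas~\ref{lem:easy} and~\ref{lem:line} starts from a fixed number of labellings of height $O(\ell^\beta)$. It applies Lemma~\ref{lem:code} and Theorem~\ref{thm:label}, an absolutely bounded number of times, to sets and covers of size $O(\ell^{2b})$, where $b\ge1$ is a bound for ranks. The height bounds in those two results are linear in $h$. So for some absolute $\kappa\ge1$, the construction yields a labelling of height $O(\ell^{\beta+\kappa b})$ after $O(\ell^{\kappa(\beta+b)})$ further operations. We use this $\kappa$ in the definition. Each construction then raises the cost by at most $\kappa b$. \emph{Inside a cost, $O(\cdot)$ always has an absolute constant.}

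\subsection{Sheaves on a line}
The system $\mathbf 1$ has cost $O(1)$. Cost is a condition at closed points, so it is preserved by restriction to a locally closed subvariety and by extension by zero. It also passes to subsystems.

\begin{lemma}\label{lem:easy}
Let $\cF$ have cost $\beta$ and rank $\le b$. The following systems have cost $\beta+O(b)$: every subquotient of $\cF$; the twist $\cF(-1)$; and $\pi_*\cF$, if $\pi$ is finite and $\pi_*\cF$ has rank $\le b$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:code}. An element of a subquotient is described by the set of labels of its representatives. An element $\phi:\mu_\ell\to\cF_{\ell,t}$ of the twist is described by the set of pairs $(\zeta,\lambda(\phi(\zeta)))$. For the last case, label the disjoint union of the sets $\cF_\ell[z']$ with $z'$ above $z$. An element $(m_s)_{\pi(s)=t}$ of a stalk of $\pi_*\cF_\ell$ is then described by $t$ and the set of labels of the $m_s$.
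\end{proof}

A sheaf on a curve has \emph{no punctual sections} if no nonzero local section has finite support. Equivalently, it embeds in $j_*j^*$ of itself for every dense open immersion $j$.

\begin{lemma}\label{lem:line}
Let $C$ be $\A^1$ or $\PP^1$, let $z$ be the spectrum of a finite extension of $K$, and let $\pi:C\times z\to z$ be the projection. Let $\cG$ be a system on $C\times z$ of cost $\beta$ with no punctual sections. If $\cG$ and $\RR^1\pi_*\cG$ have rank $\le b$, then $\RR^1\pi_*\cG$ has cost $\beta+O(b)$.
\end{lemma}

\begin{proof}
For $t\in z(\Qb)$, write $\cG_t$ for the induced sheaf on $C_{\Qb}$ with coefficients in $\F_\ell$. Choose a coordinate $x$ on $\PP^1_K$ and a finite $\Gamma_K$-stable set $S$ of finite values of $x$, such that $U=\PP^1\setminus S$ lies in $C$ and every $\cG_t$ is lisse on $U$. Include in $S$ a point $u\in C(K)$ near which every $\cG_t$ is lisse. These choices do not depend on $\ell$. Let $M_t$ be the stalk of $\cG_t$ at $u$. By hypothesis we have a labelling $\lambda$ of $\coprod_tM_t$.

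Let $\Xi$ be the set of triples $(t,\mathcal P,o)$ up to isomorphism, where $\mathcal P$ is a $\cG_t$-torsor on $C_{\Qb}$ and $o$ is a point of its stalk at $u$. Thus $\Xi=\coprod_t\HH^1(C_{\Qb},\{u\};\cG_t)$. It has $O(\ell^{2b})$ elements and maps equivariantly onto $\coprod_t\HH^1(C_{\Qb},\cG_t)$. It suffices to label $\Xi$.

The restriction $\mathcal P|_U$ is a finite \'etale cover of degree $\#M_t\le\ell^b$. Let $Y$ be its smooth compactification. Give the point $o+m$ above $u$ the tag $\lambda(m)$. Since $\cG_t$ has no punctual sections, $\mathcal P$ is a subsheaf of $j_*(\mathcal P|_U)$, where $j:U\to C$. The stalk of the latter at $s\in S\cap C$ is the set of unramified points of $Y$ above $s$. For $s\ne u$, mark those that belong to $\mathcal P_s$.

This assignment of a decorated cover is equivariant, by transport of structure. It is also injective. The tags determine $t$, the point $o$ and the action of $M_t$ on the fibre above $u$. The action on that fibre determines the action of $\cG_t$ over the connected curve $U\cup\{u\}$. The marks then determine the subsheaf $\mathcal P$.

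It remains to give presentations. The point $o$ identifies the sheets with $M_t$. Crossing the ray at $s$ acts by $m\mapsto\gamma_sm+c_s$, where $\gamma_s$ is the monodromy of $\cG_t$. The marks above $s\in(S\cap C)\setminus\{u\}$ form a coset of the stalk $(\cG_t)_s\subset M_t$. Both $c_s$ and this coset are additive functions of the class in $\HH^1(C,\{u\};\cG_t)$. The same definitions make sense for $\cG^\tp$, so these functions are reductions of fixed $\Z[1/N]$-linear maps. We can therefore write down all the presentations, and Theorem~\ref{thm:label} applies.
\end{proof}

\subsection{Direct images in a family}
To obtain an exponent linear in $B$, we must keep all ranks bounded in terms of Betti numbers, whatever the number of singular fibres. This is the purpose of the filtration in the next proof.

\begin{lemma}\label{lem:step}
Let $\pi:\A^1\times\cT\to\cT$ be the projection and let $\cF$ be a $\beta$-filtered system on $\A^1\times\cT$. Suppose that $\cF$ and all $\RR^a\pi_!\cF$ have rank $\le b$. Then every subquotient of $\RR^a\pi_!\cF$ is $(\beta+O(b))$-filtered.
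\end{lemma}

\begin{proof}
By Lemma~\ref{lem:easy} it suffices to treat $\RR^a\pi_!\cF$ itself. A system is $\beta'$-filtered if its restrictions to an open set and to the closed complement are. By base change and Noetherian induction, we may thus replace $\cT$ by any nonempty open subset.

Let $0=\cF_0\subset\dots\subset\cF_m=\cF$ be the given filtration. Shrink $\cT$ so that it is smooth and irreducible, and so that all $\cF_i$ are lisse outside a closed subvariety $Z\subset\A^1\times\cT$ that is finite \'etale over $\cT$. Let $j$ be the inclusion of the complement of $Z$. The pair $(\A^1\times\cT,Z)$ is topologically locally trivial over $\cT(\CC)$. So $j_*$ of a lisse sheaf commutes with restriction to the fibres of $\pi$. Put
$$
\cF^i=\ker\big(\cF\to j_*j^*(\cF/\cF_i)\big),\qquad \cG_i=\cF^i/\cF^{i-1},\qquad
\mathcal P_i=\frac{\cF^0\cap\cF_i}{\cF^0\cap\cF_{i-1}} .
$$
Then $\cF$ has a filtration with graded pieces $\mathcal P_1,\dots,\mathcal P_m,\cG_1,\dots,\cG_m$. So $\RR^a\pi_!\cF$ is filtered by subquotients of the systems $\RR^a\pi_!\mathcal P_i$ and $\RR^a\pi_!\cG_i$. By Lemma~\ref{lem:easy}, it is enough to show that these have rank $\le2b$ and cost $\beta+O(b)$.

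The system $\mathcal P_i$ is supported on $Z$ and embeds in $\cF_i/\cF_{i-1}$, so it has cost $\beta$. Its only nonzero direct image is $\pi_*\mathcal P_i$. This is a subquotient of $\pi_*\cF^0\subset\RR^0\pi_!\cF$, so it has rank $\le b$. Lemma~\ref{lem:easy} applies.

The systems $\cF/\cF^i$ and $\cG_i$ embed in direct images under $j$ of lisse systems. So on every fibre they have no punctual sections, and $\HH^0_c=0$. On a fibre, $\HH^2_c$ of a sheaf is the $(-1)$-twist of its monodromy coinvariants, so its rank is at most the generic rank of the sheaf. We obtain, on every fibre, an injection
$$
\HH^1_c(\cF^i/\cF^0)\hookrightarrow\HH^1_c(\cF/\cF^0)=\HH^1_c(\cF)
$$
and an exact sequence
$$
\HH^1_c(\cF^i/\cF^0)\to\HH^1_c(\cG_i)\to\HH^2_c(\cF^{i-1}/\cF^0).
$$
Hence $\RR^1\pi_!\cG_i$ has rank $\le2b$.

Outside $Z$ we have $\cG_i=\cF_i/\cF_{i-1}$, which has cost $\beta$. The proof of Lemma~\ref{lem:line} uses the cost hypothesis only at the point $u$, which we can choose outside $Z$. Apply it, above each closed point $z$, to the extension by zero of $\cG_i$ to $\PP^1$. It shows that $\RR^1\pi_!\cG_i$ has cost $\beta+O(b)$. Finally, $\RR^2\pi_!\cG_i|_z$ is a quotient of $\cG_i(-1)|_{\{u\}\times z}$, so Lemma~\ref{lem:easy} applies to it.
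\end{proof}

\begin{theorem}\label{thm:filtered}
Let $f:X\to\cT$ be the family of Theorem~\ref{thm:zeta}. On $\cT_\Q$, each system $\RR^if_!\mathbf 1$ is $O(B)$-filtered.
\end{theorem}

\begin{proof}
Let $f_k:X_\Q\to\A^{n-k}\times\cT_\Q$ forget the first $k$ coordinates. By base change, $\RR^if_{k!}\mathbf 1$ has rank $\le B_k$. We show by induction that it is $O(B_0+\dots+B_k)$-filtered. For $k=0$ this holds because $f_0$ is a closed immersion.

For $k\ge1$ write $f_k=\pi\circ f_{k-1}$, and consider the Leray spectral sequence
$$
E_2^{a,j}=\RR^a\pi_!\,\RR^jf_{k-1,!}\mathbf 1\ \Longrightarrow\ \RR^{a+j}f_{k!}\mathbf 1,\qquad 0\le a\le2.
$$
Its only differentials are $E_2^{0,j}\to E_2^{2,j-1}$. The term $E_2^{2,j}$ has rank $\le B_{k-1}$, since its stalks are coinvariants. Hence $E_2^{1,j}$ has rank $\le B_k$ and $E_2^{0,j}$ has rank $\le B_k+B_{k-1}$. Apply Lemma~\ref{lem:step} with $b=B_k+B_{k-1}$ to the subquotients $E_\infty^{a,j}$. The cost grows by $O(B_k+B_{k-1})$, as required.
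\end{proof}

\subsection{The full cohomology groups}\label{subsec:full}
Graded pieces suffice for counting points, but Theorem~\ref{thm:galois} also requires the extensions between them. Following Nori \cite{nori}, we exhibit each cohomology group as a subquotient of a single iterated $\HH^1$. Cohomology groups are regarded here as systems on $\mathrm{Spec}\,K$.

\begin{lemma}\label{lem:top}
If a system $\cF$ on $\A^n_K$ has finite cost, then so does $\HH^n(\A^n,\cF)$.
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. For $n\ge1$, change coordinates linearly so that $\cF$ is lisse outside a hypersurface $Z$ whose equation is monic of positive degree in $x_1$. Let $j$ be the inclusion of the complement, and put $\cF'=j_!j^*\cF$. Artin's vanishing theorem gives $\HH^n(Z,\cF)=0$. So $\HH^n(\A^n,\cF)$ is a quotient of $\HH^n(\A^n,\cF')$.

Let $\pi:\A^n\to\A^{n-1}$ forget $x_1$. Locally on $\CC^{n-1}$, the set $Z$ lies in a region $|x_1|<R$, outside which $\cF'$ is locally constant. So $\RR\pi_*\cF'$ can be computed on the bundle of closed discs $|x_1|\le R$, which is proper over the base. It therefore commutes with passage to fibres.

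On each fibre, $\cF'$ is the extension by zero of a lisse sheaf across a nonempty finite set. It has no punctual sections, and its cohomology is concentrated in degree one. Thus $\HH^n(\A^n,\cF')=\HH^{n-1}(\A^{n-1},\RR^1\pi_*\cF')$, and $\RR^1\pi_*\cF'$ has finite cost by Lemma~\ref{lem:line}. We conclude by induction and Lemma~\ref{lem:easy}.
\end{proof}

\begin{theorem}\label{thm:pairs}
Let $\mathcal X$ be a quasi-projective $K$-variety and $\mathcal Y$ a closed subvariety. Then $\HH^i(\mathcal X,\mathcal Y;\mathbf 1)$ has finite cost for every $i$.
\end{theorem}

\begin{proof}
There is a bundle of affine spaces over $\mathcal X$ whose total space is affine \cite{jou}. Pulling back to it does not change the cohomology, so we may assume that $\mathcal X$ is affine. We use induction on $n=\dim\mathcal X$. By excision we may replace $\mathcal X$ by the closure of $\mathcal X\setminus\mathcal Y$, so that $\dim\mathcal Y<n$.

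For $i>n$ the group vanishes. For $i=n$, choose a finite map $\nu:\mathcal X\to\A^n$ and let $j$ be the inclusion of $\mathcal X\setminus\mathcal Y$. The group is $\HH^n(\A^n,\nu_*j_!\mathbf 1)$, which has finite cost by Lemmas~\ref{lem:easy} and~\ref{lem:top}.

For $i<n$ we use the Basic Lemma of Beilinson and Nori \cite{nori}, \cite[\S2.5]{hms}. It provides a closed $K$-subvariety $\mathcal Z\supset\mathcal Y$ of dimension less than $n$, such that $\HH^m(\mathcal X(\CC),\mathcal Z(\CC);\Z)=0$ for all $m\ne n$. By the exact sequence of the triple, $\HH^i(\mathcal X,\mathcal Y;\mathbf 1)$ embeds in $\HH^i(\mathcal Z,\mathcal Y;\mathbf 1)$, which has finite cost by induction.
\end{proof}

\section{Main theorem}\label{sec:main}

We now prove the results of the introduction. We begin with the pre-processing of the family $f:X\to\cT$.

\begin{lemma}\label{lem:strata}
The scheme $\cT$ has a finite partition into integral locally closed subschemes $\cT'$, each of which either lies over a single prime or has the following properties.
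\begin{itemize}
\item[(a)] There are a nonzero $\Phi\in\Z[a_1,\dots,a_m]$ and a monic polynomial $\Psi(a,y)$ in $y$ over $\cU=\mathrm{Spec}\,\Z[a,1/\Phi]$, with invertible discriminant, such that $\cT'$ is isomorphic to the subscheme $\Psi=0$ of $\cU\times\A^1$.
\item[(b)] For all $i$ and all primes $\ell$, the sheaf $\RR^if_!\F_\ell$ is lisse on $\cT'[1/\ell]$.
\item[(c)] The graded pieces given by Theorem~\ref{thm:filtered} are lisse on $\cT'_\Q$.
\end{itemize}
\end{lemma}

\begin{proof}
By Noetherian induction, it suffices to find a nonempty open subset with these properties in an integral subscheme $\cT'$ whose function field has characteristic zero. Property (c) holds generically.

Property (b) also holds generically (compare \cite[\S3]{kl}). Indeed, by resolution of singularities, the generic fibre of $X$ has a partition into pieces that are complements of strict normal crossings divisors in smooth projective varieties. Spread this description out over an open subset of $\cT'$. There the sheaves $\RR^if_!\F_\ell$ are obtained, by kernels, cokernels and extensions, from direct images under smooth proper maps. Such direct images are lisse wherever $\ell$ is invertible.

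Finally, a transcendence basis and a primitive element of the function field show that $\cT'$ shares a dense open subset with a scheme as in (a). Any dense open subset of that scheme contains the preimage of a nonempty principal open subset of $\cU$. So all three properties hold after $\Phi$ is replaced by a multiple.
\end{proof}

For each stratum of the second kind, fix a point $a^0\in\cU(\Q)$. For each graded piece $\cL$, let $|\cL_\ell|$ be the finite \'etale $\cT'_\Q$-scheme representing $\cL_\ell$. We view it as a finite \'etale cover of $\cU_\Q$, of degree $O(\ell^B)$. Fix $\ell_0$ such that all the finitely many systems, filtrations and labelling algorithms involved are valid for $\ell>\ell_0$.

\begin{algorithm}
\caption{\texttt{Computing the zeta function}}\label{algo:main}
\begin{itemize}
\item \textbf{Input:} A finite field $\F_q$ of characteristic $p$ and a point $t\in\cT(\F_q)$.
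\item \textbf{Pre-processing:} The strata of Lemma~\ref{lem:strata}, the points $a^0$, and the topological data of the graded pieces.
\item \textbf{Output:} $Z(X_t/\F_q,T)$.
\end{itemize}
\begin{algorithmic}[1]
\STATE Find the stratum $\cT'$ containing $t$. If it lies over a single prime, run the algorithm of \cite{lw} and stop.
\STATE Find a number field $K$, a prime $\mathfrak p$ of $K$ with residue field $\F_q$, and a point $\tilde t=(\tilde a,\tilde y)\in\cT'(\cO_{K,\mathfrak p})$ reducing to $t$.
\STATE Take successive primes $\ell>\ell_0$, $\ell\ne p$, until their product exceeds $q^{2Bn}$. Perform Steps 4--6 for each such $\ell$ and each graded piece $\cL$ of each $\RR^if_!\mathbf 1$.
\STATE Label the fibre of $|\cL_\ell|$ above $a^0$, using Theorem~\ref{thm:filtered}.
\STATE Pull $|\cL_\ell|$ back along $x\mapsto a^0+x(\tilde a-a^0)$. Label the $\Gamma_K$-module $\cL_{\ell,\tilde t}$, using Theorem~\ref{thm:label}.
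\STATE Compute the characteristic polynomial of Frobenius at $\mathfrak p$ on $\cL_{\ell,\tilde t}$, using Lemma~\ref{lem:frob}.
\STATE Recover $\#X_t(\F_{q^j})$ for $1\le j\le2B$ by the Chinese remainder theorem, and from these the zeta function.
\end{algorithmic}
\end{algorithm}

The following is Theorem~\ref{thm:zeta}.

\begin{theorem}
Algorithm~\ref{algo:main} computes $Z(X_t/\F_q,T)$ in time $O((\log q)^{cB})$, with $c$ absolute.
\end{theorem}

\begin{proof}
Step~2 is carried out in Lemma~\ref{lem:lift}. In Step~5, let $S$ consist of $0$, $1$ and the roots of $\Phi(a^0+x(\tilde a-a^0))\in K[x]$. This polynomial is nonzero at $0$ and at $1$. The pullback compactifies to an $S$-cover defined over $K$ and unramified above $0$ and $1$. Take $u=0$, and use the labels from Step~4 as tags.

The stalk $\Xi=\cL_{\ell,\tilde t}$ is a $\Gamma_K$-stable subset of the fibre above $1$. To $\xi\in\Xi$ assign this cover with the single mark $\xi$. The assignment is equivariant. It is injective, because an automorphism fixing the fibre above $0$ is the identity. Lemma~\ref{lem:path} supplies a presentation, so Theorem~\ref{thm:label} applies.

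By Lemma~\ref{lem:strata}(b) and proper base change, $\HH^i_c(X_{\tilde t,\Qb},\F_\ell)$ is unramified at $\mathfrak p$. It is isomorphic to $\HH^i_c(X_{t,\overline\F_q},\F_\ell)$, compatibly with Frobenius. The modules $\cL_{\ell,\tilde t}$ are its graded pieces, so they are unramified too, and Step~6 is valid. We thus know the characteristic polynomial of the geometric Frobenius $F$ on each cohomology group. The trace formula with finite coefficients \cite{sga45} gives
$$
\#X_t(\F_{q^j})\equiv\sum_i(-1)^i\,\mathrm{Tr}\big(F^j\mid\HH^i_c(X_{t,\overline\F_q},\F_\ell)\big)\pmod\ell .
$$
Since $0\le\#X_t(\F_{q^j})\le q^{jn}$, these congruences determine the counts for $j\le2B$.

For large $\ell$ the groups above have total dimension $\le B$, hence so do the groups with $\Q_\ell$-coefficients. The numerator and denominator of the zeta function therefore have degree $\le B$, and the first $2B$ counts determine them by linear algebra. The running time is bounded in Lemma~\ref{lem:time}.
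\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), partition $\mathcal X$ into finitely many affine locally closed subschemes, and apply Theorem~\ref{thm:zeta} to each with $\cT=\mathrm{Spec}\,\Z$.

For (ii), let $\cT$ be the affine space of coefficients of one polynomial, respectively of $\binom{n+d}{n}$ polynomials, of degree $\le d$. Wan and Zhang \cite[\S1.1]{wz} bound the sum of the compactly supported Betti numbers by $(d+1)^k$ for a hypersurface of degree $\le d$ in $\A^k$. They bound it by $3(24d+12)^k$ for any subvariety of $\A^k$ cut out in degree $\le d$. Summing over $k$ gives $B\le2(d+1)^n$, respectively $B\le4(24d+12)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
We have $\HH^i_c(\mathcal X)=\HH^i(\overline{\mathcal X},\overline{\mathcal X}\setminus\mathcal X)$ for a projective closure $\overline{\mathcal X}$. So for large $\ell$, Theorem~\ref{thm:pairs} labels each of the groups in time polynomial in $\ell$. The answers for the finitely many other primes are stored.

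Let $e_1,\dots,e_b$ be the chosen basis of one of the groups, where $b$ is independent of $\ell$. The field $K_\ell=K(\lambda(e_1),\dots,\lambda(e_b))$ is the fixed field of the kernel of the representation, so $[K_\ell:K]\le\ell^{b^2}$. By (F2) we compute $K_\ell$ and its automorphisms over $K$ in polynomial time. For each automorphism $\sigma$, we look up $\sigma\lambda(e_j)=\lambda(\sigma e_j)$ among the labels. This gives the representation as an explicit homomorphism $\mathrm{Gal}(K_\ell/K)\to\mathrm{GL}_b(\F_\ell)$.
\end{proof}

\section{Complexity analyses}\label{sec:comp}

This section supplies the remaining details of Algorithm~\ref{algo:main}. Constant factors may depend on the family, but the degree of each $\poly(\cdot)$ is still absolute.

\begin{lemma}\label{lem:lift}
Step~2 takes time $O(\poly(\log q))$. The degree of $K$, and the degrees and heights of the coordinates of $\tilde t$ and of the points of $S$, are $O(\log q)$.
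\end{lemma}

\begin{proof}
Write $\F_q=\F_p[\vartheta]/(\overline\phi)$, and lift $\overline\phi$ to a monic $\phi\in\Z[\vartheta]$ with coefficients in $[0,p)$. Then $R=\Z_{(p)}[\vartheta]/(\phi)$ is a discrete valuation ring with residue field $\F_q$. Write $t=(a,y)$, and lift $a$ coefficientwise to $\tilde a\in\Z[\vartheta]^m$. Then $\Phi(\tilde a)$ is a unit of $R$.

Factor $\Psi(\tilde a,\cdot)$ over $\Q(\vartheta)$ by (F2). The monic factors have coefficients in $R$, and their product is separable modulo $p$. So exactly one of them vanishes at $y$ modulo $p$. Adjoin a root $\tilde y$ of this factor to obtain $K$, and embed $K$ in $\CC$. The ring $R[\tilde y]$ is \'etale over $R$, hence integrally closed, and the map to $\F_q$ with $\tilde y\mapsto y$ defines $\mathfrak p$.

The number $\vartheta$ has degree $\log_pq$ and height $O(\log p)$, so $\tilde a$ has height $O(\log q)$. The bounds for $\tilde y$ and $S$ follow because $\Psi$ and $\Phi$ are fixed.
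\end{proof}

\begin{lemma}\label{lem:path}
A presentation of the cover in Step~5, with its tags and with the subset $\cL_{\ell,\tilde t}$ and its addition, can be computed in time $O(\poly(\ell^B,\log q))$ from the output of Step~4.
\end{lemma}

\begin{proof}
As part of the pre-processing, fix a finite semialgebraic triangulation of $\cU(\CC)$ into open simplices, defined over the real algebraic numbers \cite[Chapter 5]{bpr}. Over each simplex, the cover $\cT'(\CC)\to\cU(\CC)$ splits into semialgebraic sheets, and $\cL^\tp$ is constant on each sheet. Store formulas for these sheets and a basis of $\cL^\tp$ on each. Whenever one simplex is a face of another, store the resulting bijection of sheets and the transition matrices.

Let a polygonal path in the $x$-line be given. Its image in $\cU(\CC)$ is again polygonal. Restrict the fixed polynomials defining the simplices to one of its segments. We obtain univariate polynomials of bounded degree. Their coefficients lie in the field generated over a fixed number field by $K$, the two endpoints in the $x$-line, and their complex conjugates. Real root isolation lists the simplices met by the segment, in order and in polynomial time. Composing the stored transitions modulo $\ell$ lifts the path.

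By Section~\ref{subsec:covers} this gives a presentation. Lifting paths to $0$ and to $1$ identifies the sheets with the fibres there. The stored formulas decide which sheet of $\cT'(\CC)$ contains $\tilde t$, and the stored basis on that sheet gives the addition.
\end{proof}

\begin{lemma}\label{lem:time}
Algorithm~\ref{algo:main} runs in time $O((\log q)^{cB})$ for an absolute constant $c$.
\end{lemma}

\begin{proof}\hfill
\begin{itemize}
\item Step 1: Only finitely many primes carry a stratum of the first kind. For fixed characteristic, degrees and number of equations, \cite[Corollary 2]{lw} computes the zeta function in time $O(\poly((\log q)^n))$. We have $n\le B$, since each $B_k\ge1$.
\item Step 2: See Lemma~\ref{lem:lift}.
\item Step 3: By Chebyshev's estimate, all the primes used satisfy $\ell=O(\log q)$.
\item Step 4: The fibre of $\cT'_\Q$ above $a^0$ is a fixed finite set of closed points. By Theorem~\ref{thm:filtered}, the time and the height of the labels are $O(\poly(\ell^B))$.
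\item Step 5: Here $r=O(1)$, while $D$ and $\#\Xi$ are $O(\ell^B)$. By Lemmas~\ref{lem:lift} and~\ref{lem:path} and Theorem~\ref{thm:label}, the time is $O(\poly(\ell^B,\log q))$.
\item Step 6: The same bound holds by Lemma~\ref{lem:frob}.
\item Step 7: This takes time $O(\poly(\log q))$.\qedhere
\end{itemize}
\end{proof}

\section{Conclusion}
Once the number of variables and the degree are bounded, zeta functions over all finite fields can be computed in deterministic polynomial time. Our algorithm lists the elements of mod-$\ell$ cohomology groups for primes $\ell$ of size about $\log q$, so an exponent linear in the Betti numbers is the natural limit of the method.

We have not obtained a running time that is also polynomial in the degree; see \cite{wan} for this problem. To our knowledge it is open for classical algorithms even for plane curves. It seems to require a way to compute the action of Frobenius on a cohomology group without listing its elements.

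\appendix
\section{Recovering Frobenius}\label{app:rec}

A labelling gives the characteristic polynomial of Frobenius without constructing a splitting field and without factoring over $\F_q$. As in Pila's algorithm \cite{pila}, we read it from the orders of kernels.

\begin{lemma}\label{lem:frob}
Let $M\ne0$ be a finite $\F_\ell[\Gamma_K]$-module, unramified at a prime $\mathfrak p$ with residue field $\F_q$. Given $K$, $\mathfrak p$, the addition of $M$ and a labelling $\lambda$, the characteristic polynomial of Frobenius at $\mathfrak p$ can be computed in time polynomial in $\#M$, $\log q$ and the length of the input.
\end{lemma}

\begin{proof}
Put $P=\prod_{m\in M}(T-\lambda(m))$. Let $Q(T_1,T_2)$ be the polynomial of degree less than $\#M$ in each variable with $Q(\lambda(m),\lambda(m'))=\lambda(m+m')$. By equivariance both have coefficients in $K$. The expansion of the product and Lagrange's formula bound the heights of these coefficients polynomially. So they can be computed numerically and recovered by (F1) and (F2). The algebra $A=K[T]/(P)$, with comultiplication $T\mapsto Q$, is the Hopf algebra of the \'etale group scheme with points $M$.

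Factor $P$ over $K$. Using (F3) in each factor of $A$, compute the integral closure $\mathcal A$ of $\cO_{K,\mathfrak p}$ in $A$. Since $M$ is unramified, $\mathcal A$ is finite \'etale over $\cO_{K,\mathfrak p}$. Hence $\mathcal A\otimes\mathcal A$ is integrally closed in $A\otimes A$, and the comultiplication maps $\mathcal A$ into it. The reduction $\overline{\mathcal A}=\mathcal A/\mathfrak p\mathcal A$ is thus an explicit Hopf algebra of dimension $\#M$ over $\F_q$. Its group of $\overline\F_q$-points is isomorphic to $M$, and the $q$-th power map induces the arithmetic Frobenius $\phi$.

For $R\in\F_\ell[T]$, the endomorphism of $\overline{\mathcal A}$ inducing $R(\phi)$ is computed by composition and convolution. The order of the kernel of an endomorphism of the group is the dimension of the quotient of $\overline{\mathcal A}$ by the ideal generated by the image of the augmentation ideal. All of this is linear algebra over $\F_q$.

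Let $b=\dim M$. If $R$ is monic and irreducible, and has multiplicity $e$ in the characteristic polynomial of $\phi$, then $\ker R(\phi)^b$ has order $\ell^{e\deg R}$. There are at most $2\,\#M$ monic polynomials of degree $\le b$ over $\F_\ell$, so we can try them all. This gives the characteristic polynomial of $\phi$, and hence that of the geometric Frobenius $\phi^{-1}$.
\end{proof}

\end{document}
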